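# The devil's staircase of parallel chip-firing on the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations going back to 1992 suggest that the activity of parallel chip-firing on a large torus is a devil's staircase in the chip density. We prove this in every dimension $d\ge2$ for a class of random initial states that includes the random-phase charge-density-wave automaton. We compute the staircase exactly in terms of the uniform spanning forest. It is continuous, it has a stair at every rational height, and the stairs have full measure if and only if $d\le4$. For $d=2$ the activity vanishes at density $17/8$ with the predicted exponent $5/8$. The proof turns the rounding argument of Wang and Lannan into a spanning-tree bijection at every irrational speed.

## 1. Introduction

Let $G=(V,E)$ be a finite connected simple graph with $|V|\ge2$, and let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. A *configuration* is a vector $\sigma\in\mathbb Z^V$, and $|\sigma|=\sum_x\sigma(x)$. In each round, every vertex with $\sigma(x)\ge\deg x$ fires, sending one chip to each neighbour. The *activity* $\operatorname{act}(\sigma)$ is the long-run fraction of rounds in which a vertex fires.

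### The problem

The *random-phase automaton* for a driven charge-density wave is this game on the torus $\mathbb Z_n^d$, started from
$$\sigma=\lfloor F+\Delta\beta\rfloor .$$
Here $F\in\mathbb R$ is the drive and the phases $\beta(x)$ are independent and uniform on $[0,1)$; see [MBLS, NM] and [TM, eqs. (3)–(4)].

Middleton, Biham, Littlewood and Sibani [MBLS] found numerically, for $d=2,3$, that the activity approaches a *complete* devil's staircase, meaning that the stairs have full measure. For $d=2$ they estimated the dimension of the remaining set as $0.75\pm0.04$. Renormalization arguments [NF, NM] predict that for $d=2$ the activity vanishes at threshold with exponent $5/8$. A link with loop-erased random walk was conjectured in [FLDW].

Bagnoli, Cecconi, Flammini and Vespignani [BCFV] observed a staircase for randomly dropped chips, and could not decide whether the limiting curve is continuous. Levine [L1] asked for an explanation of this mode locking on graphs other than the complete graph.

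### Previous results

Devil's staircases were proved for complete graphs by Levine [L1], and for dense Erdős–Rényi graphs by Kiss, Levine and Tóthmérész [KLT]. Trees and cycles have only the stairs $0,\frac12,1$ [BG, DA]. On general graphs, Bu, Choi and Xu [BCX] found the chip counts that force activity $0$ or $1$. Wang and Lannan [WL] proved that $2|E|-|V|<|\sigma|<2|E|$ forces activity $\frac12$. On $\mathbb Z_n^2$ this is the density window $(3,4)$.

To my knowledge, for random initial states on the lattice with $d\geq 2$, no other stair had been proved to exist, and the existence and continuity of a limiting curve were open.

### New results

In the uniform spanning forest of $\mathbb Z^d$, let $L$ be one plus the length of the path between two fixed neighbours. Put $L=\infty$ if they lie in different trees. For $0\le a\le 1$ define
$$\boxed{\,Z_d(a)=d-\frac12+2d\;\mathbb E\!\left[\frac{\lfloor aL\rfloor+\frac12}{L}\right]\,}\tag{1}$$
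where the fraction is read as $a$ when $L=\infty$. Set $\zeta_c=Z_d(0)$, and let
$$A_d(\zeta)=\operatorname{Leb}\{a\in(0,1):Z_d(a)\le\zeta\}$$
be the generalized inverse of $Z_d$.

Two configurations are *equivalent* if they differ by an element of $\Delta\mathbb Z^V$. Fix a root $s\in V$. The *sandpile group* is $\mathcal K=\mathbb Z^V/(\Delta\mathbb Z^V+\mathbb Z\delta_s)$. By the matrix-tree theorem, its order is the number $\tau(G)$ of spanning trees. For a random configuration $\sigma$ with image $[\sigma]\in\mathcal K$, define the *entropy deficit*
$$\operatorname{Def}(\sigma)=\log\tau(G)-\operatorname{Ent}([\sigma]),$$
where Ent is Shannon entropy.

**Theorem 1 (the limit).** *Let $d\ge2$. Let $\sigma_n$ be random configurations on $\mathbb Z_n^d$ with $|\sigma_n|/n^d\to\zeta$ in probability and $\operatorname{Def}(\sigma_n)=o(n^d)$. Then*
$$\operatorname{act}(\sigma_n)\to A_d(\zeta)\quad\text{in probability.}$$
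*If $A_d$ is constant near $\zeta$, then $\mathbb P(\operatorname{act}(\sigma_n)=A_d(\zeta))\to1$. The hypotheses hold for:*

*(a) the random-phase automaton with $F=\zeta+\frac12$;*

*(b) the stationary abelian sandpile on $\mathbb Z_n^d$ with sink $s$, plus $\lfloor(\zeta-\zeta_c)n^d\rfloor$ chips placed independently of it, for $\zeta\ge\zeta_c$;*

*(c) the constant configuration $-h_n$ plus $\lfloor(h_n+\zeta)n^d\rfloor$ independent uniformly placed chips, for any integers $h_n\to\infty$, however slowly.*

**Theorem 2 (the staircase).** *Let $d\ge2$, and let $\Lambda$ be the set of points near which $A_d$ is not constant.*

*(i) $A_d$ is continuous and nondecreasing. It vanishes exactly on $(-\infty,\zeta_c]$, and $A_d(4d-1-\zeta)=1-A_d(\zeta)$. Each irrational value in $(0,1)$ is taken once. Each reduced fraction $p/q\in(0,1)$ is taken on an interval of length*
$$w_q=2d\sum_{\ell<\infty,\ q\mid\ell}\frac{\mathbb P(L=\ell)}{\ell}>0 .$$

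*(ii) $\Lambda$ is nowhere dense and has measure $2d\,\mathbb P(L=\infty)$. So the staircase is complete if and only if $d\le4$.*

*(iii) For $d=2$, we have $\zeta_c=\frac{17}8$, the stair at height $\frac12$ is $[\frac{23}8,\frac{33}8]$, and*
$$A_2(\zeta_c+\varepsilon)=\varepsilon^{5/8+o(1)}\qquad(\varepsilon\downarrow0).$$
*The upper box dimension of $\Lambda$ is at most $10/13\approx0.769$.*

*(iv) For $d\ge5$, $A_d(\zeta_c+\varepsilon)\sim\varepsilon/(2d\,\mathbb P(L=\infty))$.*

Behind both theorems is an exact count that holds on every graph. An *oriented cycle* is a directed simple cycle, without a distinguished starting point. We include one cycle $x\to y\to x$ of length $2$ for each edge. Let $G/C$ be the multigraph obtained by identifying the vertices of $C$.

**Theorem 3 (mode locking on any graph).** *For each reduced fraction $p/q\in(0,1)$, the number of equivalence classes of configurations with activity $p/q$ is*
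$$\sum_{C:\ q\text{ divides }|C|}\tau(G/C),$$
*summed over oriented cycles. In particular, $p/q$ occurs as an activity if and only if $q=2$ or $q$ divides the length of a cycle of $G$.*

Case (c) also bears on a conjecture of Poghosyan, Poghosyan, Priezzhev and Ruelle [PPPR]: the threshold density from initial height $-h$ tends to the stationary density as $h\to\infty$. Levine [L2] proved this for a fixed graph. Theorems 1 and 2 show that on $\mathbb Z_n^2$ the threshold density tends to $17/8$ in probability as $h,n\to\infty$ at any relative rate.

**What is not proved.** The simulations in [BCFV] drop chips on an empty torus. Theorem 1 does not cover that initial law. Its threshold is numerically $2.125288$ rather than $17/8$ [FLW], so (1) should not be exact for it. I also prove no lower bound on the dimension in (iii).

### Method

Wang and Lannan compare the number of firings $u_t(x)$ with uniform motion $at$. They read each vertex at its own extremal time, and round the resulting offsets along edges. For a periodic game of activity $a<1$, with $\phi(x)=\min_t(u_t(x)-at)$, their argument gives
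$$\sigma(x)<\sum_{y\sim x}\bigl(\lfloor a+\phi(x)-\phi(y)\rfloor+1\bigr).$$
When $a<\frac12$, summing over $x$ gives their bound $|\sigma|\le 2|E|-|V|$.

We keep these inequalities vertex by vertex and use them as certificates for the activity. For irrational $a$ it suffices to take $\phi$ equal to $-a$ times the depth in a spanning tree. This reduces the dynamics to one statistic of a uniform spanning tree. We compute its mean exactly and prove that it concentrates.

### Facts used about spanning trees

**(F1)** For $d\ge2$, the uniform spanning tree of $\mathbb Z_n^d$ converges locally in law to the uniform spanning forest of $\mathbb Z^d$. Almost surely, every tree of this forest is infinite with one end. The forest is almost surely connected if $d\le4$ and almost surely disconnected if $d\geq5$. For $d=2$ its law is self-dual [P, BLPS, LyP].

**(F2)** In the uniform spanning tree of a finite graph, the path from $x$ to $y$ has the law of loop-erased random walk [P].

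**(F3)** If $f:\{0,1\}^E\to\mathbb R$ is $c$-Lipschitz for Hamming distance and $T$ is a uniform spanning tree, then $\mathbb P(|f(T)-\mathbb Ef(T)|\ge t)\le2\exp(-t^2/(8c^2|V|))$ [PP].

**(F4)** In the uniform spanning tree of $\mathbb Z^2$, the path from a vertex to infinity contains a given neighbour with probability $5/16$ [PPR, KW].

**(F5)** Let $d_{\mathcal U}$ be the path distance in that tree. There are $c,C>0$ such that for $x\neq y$ and $\lambda\ge2$ [BCK, Theorem 1.6],
$$\mathbb P\bigl(d_{\mathcal U}(x,y)<\lambda^{-1}\|x-y\|_\infty^{5/4}\bigr)\le Ce^{-c\lambda^4},$$
$$\mathbb P\bigl(d_{\mathcal U}(x,y)\ge\lambda\|x-y\|_\infty^{5/4}\bigr)\le C(1+\log\lambda)^C\lambda^{-3/5}.$$

## 2. Certificates for the activity

During the game the height at $x$ stays at least $\min(\sigma(x),0)$, and the total is conserved. So the game is eventually periodic. The firing counts over a period lie in the kernel of $\Delta$, hence are constant. Thus $\operatorname{act}(\sigma)$ is well defined and rational.

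The vector of firing counts after $t$ rounds is $M^t(0)$, where
$$M(u)(x)=u(x)+\mathbf 1\{\sigma(x)+\Delta u(x)\ge\deg x\},\qquad u\in\mathbb Z^V .$$
The map $M$ is monotone; this is Middleton's no-passing rule [M]. Indeed, if $u\le u'$, then at each $x$ either $u(x)+1\le u'(x)$, or $u(x)=u'(x)$ and $\Delta u(x)\le\Delta u'(x)$.

The map $M$ also commutes with adding integer constants. Therefore $M^t(u)(x)/t\to\operatorname{act}(\sigma)$ for every $u$ and $x$. It follows that equivalent configurations have the same activity. The activity is also nondecreasing in $\sigma$.

**Lemma 4.** *Let $a\in[0,1]$ and $\phi\in\mathbb R^V$.*

*(i) If $\sigma(x)\ge\sum_{y\sim x}\lceil a+\phi(x)-\phi(y)\rceil$ for all $x$, then $\operatorname{act}(\sigma)\ge a$.*

*(ii) If $\sigma(x)<\sum_{y\sim x}(\lfloor a+\phi(x)-\phi(y)\rfloor+1)$ for all $x$, then $\operatorname{act}(\sigma)\le a$.*

*Proof.* Put $w_t=\lfloor\phi+at\rfloor$. Then $w_{t+1}-w_t\in\{0,1\}^V$ and
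$$\lfloor a+\phi(x)-\phi(y)\rfloor\le w_{t+1}(x)-w_t(y)\le\lceil a+\phi(x)-\phi(y)\rceil .$$

(i) If $w_{t+1}(x)=w_t(x)+1$, summing the right inequality over $y\sim x$ gives $\deg x-\Delta w_t(x)\le\sigma(x)$. Hence $w_{t+1}\le M(w_t)$, and so $w_t\le M^t(w_0)$.

(ii) If $w_{t+1}(x)=w_t(x)$, summing the left inequality gives $\sigma(x)<\deg x-\Delta w_t(x)$. Hence $w_{t+1}\ge M(w_t)$, and so $w_t\ge M^t(w_0)$.

In both cases, divide by $t$ and let $t\to\infty$. ∎

## 3. A tree bijection at every irrational speed

Fix an irrational $a\in(0,1)$ and a total order $\prec$ on $V$. For a spanning tree $T$ rooted at $s$, let $\operatorname{par}(x)$ be the parent of $x\neq s$, and let $\operatorname{dep}(x)$ be the tree distance from $x$ to $s$. For neighbours $x,y$ in $G$, put
$$k_{xy}=1+\operatorname{dep}(y)-\operatorname{dep}(x).$$
Define
$$\eta_T(x)=\sum_{y\sim x}\lceil ak_{xy}\rceil+\#\{y\sim x:\ k_{xy}=0,\ y\prec\operatorname{par}(x)\},\qquad N_a(T)=|\eta_T|.$$
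At $x=s$ no $k_{sy}$ vanishes, and the second term is zero.

Since $a$ is irrational, $\lceil ak\rceil=\lfloor ak\rfloor+1$ unless $k=0$. Also $k_{x,\operatorname{par}(x)}=0$. Therefore
$$\sum_{y\sim x}\lceil ak_{xy}\rceil\le\eta_T(x)<\sum_{y\sim x}(\lfloor ak_{xy}\rfloor+1)\qquad(x\ne s),\tag{2}$$
and at $x=s$ the three quantities are equal.

**Proposition 5.** *The map $T\mapsto[\eta_T]$ is a bijection from spanning trees to $\mathcal K$. If $T_a(\sigma)$ denotes the tree corresponding to $[\sigma]$, then*
$$\operatorname{act}(\sigma)>a\iff|\sigma|\ge N_a(T_a(\sigma)).\tag{3}$$

For $a<1/|V|$, the restriction of $\eta_T$ to $V\setminus\{s\}$ is the recurrent sandpile given by the burning bijection of Majumdar and Dhar [MD]. In that case (3) is the stabilizability test used in [L2].

*Proof.* Put $\phi=-a\operatorname{dep}$, so that $a+\phi(x)-\phi(y)=ak_{xy}$.

Both sets have $\tau(G)$ elements, so it suffices to prove injectivity. Suppose $\eta_{T'}=\eta_T+\Delta f$ off $s$, where $f\in\mathbb Z^V$. We may assume $f(s)=0$. Let $\phi'=-a\operatorname{dep}'$ be the function associated with $T'$, and put $\psi=\phi'+f$. The left inequality in (2) for $T'$ gives
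$$\eta_T(x)\ge\sum_{y\sim x}\lceil a+\psi(x)-\psi(y)\rceil\qquad(x\ne s).\tag{4}$$

Suppose that $\max(\psi-\phi)>0$. Among the maximizers choose $x$ of least depth in $T$. Then $x\ne s$, and for each $y\sim x$,
$$a+\psi(x)-\psi(y)\ge ak_{xy}.$$
This inequality is strict when $k_{xy}=0$, because $y$ then has smaller depth than $x$. So for every $y\sim x$,
$$\lceil a+\psi(x)-\psi(y)\rceil\ge\lfloor ak_{xy}\rfloor+1 .$$
Now (4) contradicts the right inequality in (2). Hence $\phi'+f\le\phi$. Exchanging $T$ and $T'$ gives equality.

Thus $a(\operatorname{dep}'-\operatorname{dep})=f$ is integer valued. Since $a$ is irrational, $\operatorname{dep}'=\operatorname{dep}$ and $f=0$. The second term in the definition of $\eta_T(x)$ then determines $\operatorname{par}(x)$, so $T=T'$.

For (3), let $T=T_a(\sigma)$. Then $\sigma$ is equivalent to $\eta_T+m\delta_s$ with $m=|\sigma|-N_a(T)$. If $m\ge0$, then (2) and Lemma 4(i) give $\operatorname{act}(\sigma)\ge a$. If $m<0$, then (2) and Lemma 4(ii) give $\operatorname{act}(\sigma)\le a$. The activity is rational, so it differs from $a$. ∎

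## 4. The mean of $N_a$

From now on $T$ is a uniform spanning tree. Sums over $(x,y)$ run over ordered pairs of neighbours in $G$. Let $D(x)$ be the set of descendants of $x$, including $x$. Let $L_{xy}$ be one plus the tree distance between $x$ and $y$.

For $k\ne0$ put $\gamma(k)=\lfloor ak\rfloor+\frac12-ak$. This function is odd, and $|\gamma|\le\frac12$. Define
$$g_{xy}=\begin{cases}\gamma(k_{xy})&\text{if }k_{xy}\ne0,\\ \frac12&\text{if }k_{xy}=0,\ y\prec\operatorname{par}(x),\\ 0&\text{if }y=\operatorname{par}(x),\\ -\frac12&\text{if }k_{xy}=0,\ y\succ\operatorname{par}(x).\end{cases}$$
The parent contributes $0$ to $\eta_T(x)$. Every other neighbour $y$ contributes $ak_{xy}+\frac12+g_{xy}$. Since $k_{xy}+k_{yx}=2$,
$$N_a(T)=2a|E|+|E|-\frac{|V|-1}2+\sum_xX_x+\sum_xY_x,\tag{5}$$
where
$$X_x=\sum_{y\sim x,\ y\notin D(x)}g_{xy},\qquad Y_x=\sum_{y\sim x,\ y\in D(x)}\gamma(L_{xy}).$$
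Here we used that $k_{xy}=L_{xy}$ when $y\in D(x)$. Note that $X_s=0$.

**Lemma 6.** *For $x\ne s$, the conditional mean of $X_x$ given $(\operatorname{par}(z))_{z\ne x,s}$ is zero.*

*Proof.* The conditioning determines $D(x)$ and all depths outside $D(x)$. It leaves $\operatorname{par}(x)$ uniform on the set $P$ of neighbours of $x$ outside $D(x)$. If $\operatorname{par}(x)=z$ and $y\in P$, then $k_{xy}=\operatorname{dep}(y)-\operatorname{dep}(z)$. So $g_{xy}$ is an antisymmetric function of $(y,z)\in P^2$, and its sum over $P^2$ is zero. ∎

The next lemma is a length-weighted form of the relation between spanning unicycles and the looping constant in [LeP, KaW].

**Lemma 7.** *For any function $f$ on the positive integers,*
$$\mathbb E\sum_{(x,y):\,y\in D(x)}f(L_{xy})=\sum_C\frac{\tau(G/C)}{\tau(G)}f(|C|)=\sum_{(x,y)}\mathbb E\frac{f(L_{xy})}{L_{xy}} .$$

*Proof.* To a pair $(T,(x,y))$ attach the oriented cycle that steps from $x$ to $y$ and returns along $T$. Its length is $L_{xy}$.

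The pairs giving a fixed $C$ arise as follows. Choose a spanning tree $T_0$ of $G/C$ and an arc $(x,y)$ of $C$. Then add to $T_0$ the path along $C$ from $y$ to $x$. So there are $|C|\,\tau(G/C)$ such pairs, which gives the second equality.

Viewed in $G$, the tree $T_0$ is a forest with exactly one vertex of $C$ in each component. Let $x_0$ be the vertex of $C$ in the component of $s$. The path in $T$ from $y$ to $s$ follows $C$ as far as $x_0$ and then follows $T_0$. It contains $x$ if and only if $x=x_0$. So for each $T_0$ exactly one arc has $y\in D(x)$, which gives the first equality. ∎

Take expectations in (5), using Lemma 6 and Lemma 7 with $f=\gamma$. A second use of Lemma 7 rewrites the result as a sum over cycles:
$$\mathbb EN_a-|E|+\frac{|V|-1}2=\sum_{(x,y)}\mathbb E\frac{\lfloor aL_{xy}\rfloor+\frac12}{L_{xy}}=\sum_C\frac{\tau(G/C)}{\tau(G)}\Bigl(\lfloor a|C|\rfloor+\frac12\Bigr).\tag{6}$$

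**Proof of Theorem 3.** Equivalence classes correspond bijectively to pairs $([\sigma],|\sigma|)\in\mathcal K\times\mathbb Z$. Let $a<a'$ be irrationals in $(0,1)$. By (3), the activity lies in $(a,a')$ exactly when
$$N_a(T_a(\sigma))\le|\sigma|<N_{a'}(T_{a'}(\sigma)).$$
Also by (3), the left endpoint is at most the right one. Sum the difference of the endpoints over $\mathcal K$, and use the two bijections. The number of classes with activity in $(a,a')$ is
$$\tau(G)\,(\mathbb EN_{a'}-\mathbb EN_a)=\sum_C\tau(G/C)\bigl(\lfloor a'|C|\rfloor-\lfloor a|C|\rfloor\bigr).$$
Let $a\uparrow p/q$ and $a'\downarrow p/q$. ∎

## 5. Concentration on the torus

Let $G=\mathbb Z_n^d$ with $d\ge2$ and $n\ge3$, and write $v=n^d$. Then $|X_x|,|Y_x|\le d$.

**Proposition 8.** *For every $\varepsilon>0$ there are $c>0$ and $n_0$ such that, for all $n\ge n_0$ and all irrational $a\in(0,1)$,*
$$\mathbb P\bigl(|N_a(T)/v-Z_d(a)|>\varepsilon\bigr)\le e^{-cv}.$$

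*Proof.* No constant below depends on $a$.

**Step 1: the mean.** By symmetry, all $L_{xy}$ have the law of a single variable $L_n$. By (1) and (6),
$$\frac{\mathbb EN_a}v-Z_d(a)=\frac1{2v}+2d\sum_{\ell<\infty}\frac{\gamma(\ell)}\ell\bigl(\mathbb P(L_n=\ell)-\mathbb P(L=\ell)\bigr).$$
Each difference of probabilities tends to $0$ by (F1). The terms with $\ell>\ell_0$ contribute at most $2d/\ell_0$. So $\mathbb EN_a/v\to Z_d(a)$ uniformly in $a$.

**Step 2: the sum of the $Y_x$.** Fix $\theta\in(0,1)$. For an integer $R\ge1$, call $x$ *light* if its distance from $s$ in $G$ is at least $R$ and $|D(x)|\le R$. Otherwise call $x$ *heavy*. Let $H$ be the number of heavy vertices, and let $Y'=\sum_{x\text{ light}}Y_x$.

A vertex $x$ at distance at least $R$ from $s$ is light exactly when deleting some tree edge at $x$ leaves $x$ in a component with at most $R$ vertices. Such a component cannot contain $s$, so it equals $D(x)$. Hence $\mathbf 1\{x\text{ light}\}$ and $Y_x\mathbf 1\{x\text{ light}\}$ depend only on the edges within distance $R$ of $x$.

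By local convergence and one-endedness (F1), we can fix $R$ so that $\mathbb EH\le\theta v$ for all large $n$. Both $H$ and $Y'$ are sums of bounded local functions. So they extend to functions on $\{0,1\}^E$ with Lipschitz constants depending only on $d$ and $R$. By (F3), there is $c_1>0$ with
$$\mathbb P(H>2\theta v)\le2e^{-c_1v},\qquad\mathbb P(|Y'-\mathbb EY'|>\theta v)\le2e^{-c_1v}.\tag{7}$$
Outside these two events, $|\sum Y_x-\mathbb E\sum Y_x|\le(3d+1)\theta v$.

**Step 3: products of the $X_x$.** The variables $X_x$ are not local, so we use the cancellation in Lemma 6 instead.

Let $\operatorname{Anc}(x)$ be the union of the tree paths to $s$ from $x$ and from its neighbours in $G$. For $W\subseteq V$, call $x\in W$ *free* if $x\notin\operatorname{Anc}(x')$ for every $x'\in W\setminus\{x\}$. We claim that
$$\Bigl|\mathbb E\prod_{x\in W}\frac{X_x}d\Bigr|\le\mathbb P(W\text{ has no free vertex}).\tag{8}$$

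We may assume $s\notin W$, since $X_s=0$. Suppose that $x$ is free in $T$, and that the spanning tree $T'$ differs from $T$ only in the parent of $x$.

For $x'\in W\setminus\{x\}$, the paths defining $\operatorname{Anc}(x')$ avoid $x$, so they are the same in $T'$. These paths determine $X_{x'}$.

The set $\operatorname{Anc}(x)$ is also unchanged. It consists of $x$, the paths to $x$ from its neighbours in $D(x)$, and the paths to $s$ from all its neighbours outside $D(x)$. None of these depends on the parent of $x$.

So $T$ and $T'$ have the same free vertices. Let $\mathcal E_x$ be the event that $x$ is the $\prec$-first free vertex. We have shown that $\mathbf 1_{\mathcal E_x}\prod_{x'\in W\setminus\{x\}}X_{x'}$ is a function of $(\operatorname{par}(z))_{z\ne x,s}$. By Lemma 6, each $\mathcal E_x$ contributes zero to the expectation in (8). This proves the claim.

**Step 4: the sum of the $X_x$.** Let $b=(2R+1)^d$ and $0<t\le1/(2b^2)$. Form an auxiliary graph on $V$ by joining distinct vertices at distance at most $R$. Its degrees are at most $b$. It has at most $vb^{2j}$ connected vertex sets of size $j$, since each is traced by a walk of length $2(j-1)$.

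If $x\in W$ is light and not free, then $D(x)$ contains another vertex $x'\in W$ or a neighbour of one. So $x$ and $x'$ are joined in the auxiliary graph. Thus, if $W$ has no free vertex, each singleton component of $W$ in that graph is heavy. Splitting $W$ into components gives, for every $T$,
$$\sum_{W\text{ with no free vertex}}t^{|W|}\le(1+t)^H\exp\Bigl(v\sum_{j\ge2}(b^2t)^j\Bigr)\le\exp(tH+2b^4t^2v).$$

Put $S=\sum_xX_x/d$. We have $e^{z-z^2}\le1+z$ for $|z|\le\frac12$. Expanding the product below and using (8), we get
$$\mathbb Ee^{\pm tS}\le e^{t^2v}\,\mathbb E\prod_x\Bigl(1\pm\frac{tX_x}d\Bigr)\le e^{(2b^4+1)t^2v}\,\mathbb Ee^{tH}.$$
Take $t=\min\{c_1,\theta/(2b^4+1)\}$. By (7), $\mathbb Ee^{tH}\le3e^{2t\theta v}$. Markov's inequality now gives
$$\mathbb P(|S|>4\theta v)\le6e^{-t\theta v}.$$

Combining this with (5) and Step 2,
$$\mathbb P(|N_a-\mathbb EN_a|>8d\theta v)\le6e^{-t\theta v}+4e^{-c_1v}.$$
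Choose $\theta<\varepsilon/(16d)$ and apply Step 1. ∎

## 6. Proof of Theorem 1

**Convergence.** The deficit $\operatorname{Def}(\sigma)$ is the relative entropy of the law $\mu$ of $[\sigma]$ with respect to the uniform law $\nu$ on $\mathcal K$. The standard entropy inequality gives, for every nonempty $B\subseteq\mathcal K$,
$$\mu(B)\log\frac1{\nu(B)}\le\operatorname{Def}(\sigma)+\log2 .$$
Under $\nu$ the tree $T_a$ is uniform, by Proposition 5. So Proposition 8 gives, for each $\varepsilon>0$ and large $n$,
$$\sup_{a}\,\mathbb P\bigl(|N_a(T_a(\sigma_n))/v-Z_d(a)|>\varepsilon\bigr)\le\frac{\operatorname{Def}(\sigma_n)+\log2}{cv}\longrightarrow0 .$$
By (3), there is therefore a sequence $\delta_n\to0$, depending on $\varepsilon$ but not on the irrational $a$, such that
$$\begin{aligned}Z_d(a)\le\zeta-2\varepsilon&\ \Longrightarrow\ \mathbb P(\operatorname{act}(\sigma_n)>a)\ge1-\delta_n,\\ Z_d(a)\ge\zeta+2\varepsilon&\ \Longrightarrow\ \mathbb P(\operatorname{act}(\sigma_n)>a)\le\delta_n.\end{aligned}\tag{9}$$

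Let $r=A_d(\zeta)$. The function $Z_d$ is strictly increasing, as shown at the start of Section 7. So $Z_d(a)<\zeta$ for $a<r$, and $Z_d(a)>\zeta$ for $a>r$. Hence (9) gives $\operatorname{act}(\sigma_n)\to r$ in probability.

Suppose that $A_d=r$ on $[\zeta-2\varepsilon,\zeta+2\varepsilon]$. Then the first line of (9) applies to all irrational $a<r$, and the second to all irrational $a>r$. Letting $a\to r$ with $n$ fixed gives $\mathbb P(\operatorname{act}(\sigma_n)=r)\ge1-2\delta_n$.

**Case (a).** Given $z\in\mathbb Z^V$, choose $f\in\mathbb R^V$ with $\Delta f=z-|z|\delta_s$. The phases $\beta'=\beta+f-\lfloor\beta+f\rfloor$ have the same law as $\beta$, and
$$\lfloor F+\Delta\beta'\rfloor=\lfloor F+\Delta\beta\rfloor+z-|z|\delta_s-\Delta\lfloor\beta+f\rfloor .$$
So the law of $[\sigma_n]$ is invariant under all translations of $\mathcal K$, and the deficit is zero.

Next, $Fv-|\sigma_n|$ is the sum of the fractional parts of $F+\Delta\beta(x)$. Each is uniform on $[0,1)$, and two of them are independent when the sites are at distance greater than $2$. By Chebyshev's inequality, $|\sigma_n|/v\to F-\frac12$ in probability.

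**Case (b).** The stationary sandpile $\rho$ is uniform on the recurrent configurations, and these represent each element of $\mathcal K$ once [D]. We set $\rho(s)=0$. After adding an independent configuration the class is still uniform, so the deficit is zero.

For irrational $a<1/v$, the burning bijection shows that $|\rho|$ has the law of $N_a(T)-2d$. Since $Z_d(a)\to\zeta_c$ as $a\downarrow0$, Proposition 8 gives $|\rho|/v\to\zeta_c$ in probability.

**Case (c).** Fix $\lambda>0$. Let $\pi$ have independent Poisson($\lambda$) coordinates, and let $\rho$ be an independent stationary sandpile. Then $[\pi-\rho]$ is uniform, and $0\le\rho\le2d-1$.

For $0\le j\le2d-1$, the relative entropy of the law of $\pi(x)$ with respect to that of $\pi(x)-j$ is
$$\sum_{i=1}^j\mathbb E\log\frac{\pi(x)+i}\lambda\le\sum_{i=1}^j\frac i\lambda\le\frac{2d^2}\lambda .$$
Relative entropy is convex, is additive over products, and does not increase under maps. Hence $\operatorname{Def}(\pi)\le2d^2v/\lambda$.

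Let $\operatorname{Def}_m$ be the deficit of $m$ independent uniformly placed chips. It is nonincreasing in $m$, since adding an independent group element cannot decrease entropy. Conditioning on $|\pi|$ gives
$$\mathbb E\operatorname{Def}_{|\pi|}\le\operatorname{Def}(\pi)+\operatorname{Ent}(|\pi|).$$
Since $\mathbb P(|\pi|\le2\lambda v)\ge\frac12$, it follows that
$$\operatorname{Def}_m\le4d^2v/\lambda+O_{d,\lambda}(\log n)\qquad\text{for all }m\ge2\lambda v .$$
As $\lambda$ is arbitrary, $\operatorname{Def}_m=o(v)$ whenever $m/v\to\infty$. Subtracting $h_n$ at every site does not change the deficit. ∎

## 7. Proof of Theorem 2

**Part (i).** Two neighbours in $\mathbb Z^d$ are joined by a self-avoiding path of every odd length $\ell-1$. Random walk follows a given such path with probability $(2d)^{1-\ell}$. By (F2) and (F1), $\mathbb P(L=\ell)\ge(2d)^{1-\ell}$ for every even $\ell\ge2$.

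By (1),
$$Z_d(a)=\zeta_c+2d\,\mathbb P(L=\infty)\,a+2d\sum_{\ell<\infty}\mathbb P(L=\ell)\frac{\lfloor a\ell\rfloor}\ell .\tag{10}$$
The series converges uniformly. So $Z_d$ is nondecreasing, right-continuous, and continuous at irrationals. At $p/q$ it jumps by $w_q$, which is positive because of the term $\ell=2q$.

Hence $Z_d$ is strictly increasing. Its generalized inverse $A_d$ is therefore continuous, vanishes exactly on $(-\infty,\zeta_c]$, and satisfies
$$A_d^{-1}(r)=[Z_d(r-),Z_d(r)]\qquad(0<r<1).$$
For irrational $a$ we have $\lfloor a\ell\rfloor+\lfloor(1-a)\ell\rfloor=\ell-1$. So $Z_d(a)+Z_d(1-a)=4d-1$, which gives the symmetry.

**Part (ii).** The set $\Lambda$ is closed. By continuity, any interval on which $A_d$ is not constant contains a whole stair. So $\Lambda$ is nowhere dense.

The set $\Lambda$ is the interval $[Z_d(0),Z_d(1-)]$ with the open stairs removed. The stairs account for exactly the jumps in (10). What remains has measure $2d\,\mathbb P(L=\infty)$. By (F1) and lattice symmetry, this is zero if and only if $d\le4$.

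**Part (iv).** Divide $Z_d(a)-\zeta_c$ by $a$ and use (10). As $a\downarrow0$, the series contributes $o(1)$ by dominated convergence. So $Z_d(a)-\zeta_c\sim2d\,\mathbb P(L=\infty)\,a$, and inverting gives the claim.

**Part (iii): the constants.** Let $d=2$. Apply Lemma 7 on $\mathbb Z_n^2$ with $f=1$, and divide by $4v$. The right side tends to $\mathbb E[1/L]$.

On the left, the event $y\in D(x)$ is determined locally when $x$ is light. The expected fraction of heavy vertices can be made arbitrarily small, as in Step 2 above. So the left side tends to the probability in (F4), and $\mathbb E[1/L]=5/16$. Since $L$ is finite and even,
$$\zeta_c=\tfrac32+2\cdot\tfrac5{16}=\tfrac{17}8,\qquad Z_2(\tfrac12)=\zeta_c+2=\tfrac{33}8,\qquad w_2=4\cdot\tfrac5{16}=\tfrac54 .$$

**The tail of $L$.** We claim that
$$\mathbb P(L\ge k)=k^{-3/5+o(1)}.\tag{11}$$
The upper bound is the second estimate in (F5).

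For the lower bound, let $r$ be a large integer and put $k_r=r^{5/4}/\log r$. Let $\mathcal G$ be the event that $d_{\mathcal U}(x,y)\ge k_r$ for all $x,y\in[-4r,4r]^2$ with $\|x-y\|_\infty\ge r$. The first estimate in (F5) and a union bound give $\mathbb P(\mathcal G^c)=O(r^{-10})$.

Orient the tree towards its end. On $\mathcal G$, the origin has at least $k_r$ ancestors in the annulus $2r\le\|x\|_\infty\le4r$, because its path to infinity crosses that annulus. By translation invariance, the expected numbers of ancestors and of descendants of the origin in the annulus are equal. Hence
$$\mathbb P\bigl(D(0)\text{ contains some }x\text{ with }\|x\|_\infty\ge2r\bigr)\ge\frac{k_r}{2(8r+1)^2}.$$

Let $e$ be the edge from $0$ to its parent. The dual edge of $e$ closes a cycle in the dual tree, and this cycle surrounds $D(0)$. On the event above, the cycle reaches sup-distance at least $r$ from both endpoints of that dual edge. There are four possible edges $e$. By self-duality and lattice symmetry, the tree path from $0$ to a fixed neighbour reaches sup-distance $r$ with probability at least $k_r/(8(8r+1)^2)$.

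On $\mathcal G$, such a path has length at least $k_r$. Therefore
$$\mathbb P(L\ge k_r)\ge\frac{k_r}{8(8r+1)^2}-O(r^{-10})=k_r^{-3/5+o(1)}.$$
Since $k_{r+1}/k_r\to1$, this proves (11).

**The exponent.** The ratio $\lfloor aL\rfloor/L$ is zero when $L<1/a$, and lies in $[a/2,a]$ otherwise. By (10),
$$2a\,\mathbb P(L\ge1/a)\le Z_2(a)-\zeta_c\le4a\,\mathbb P(L\ge1/a).$$
By (11), $Z_2(a)-\zeta_c=a^{8/5+o(1)}$. Inverting gives $A_2(\zeta_c+\varepsilon)=\varepsilon^{5/8+o(1)}$.

**The dimension.** Remove from $[\zeta_c,7-\zeta_c]$ the open stairs with denominator at most $Q$. At most $Q^2$ intervals remain, and they cover $\Lambda$. All jumps in (10) coming from terms with $\ell\le Q$ have been removed. So the remaining intervals have total length at most $4\,\mathbb P(L>Q)$.

By (11), $\Lambda$ is therefore covered by $Q^{2+o(1)}$ intervals of length $Q^{-13/5}$. Its upper box dimension is at most $2/(13/5)=10/13$. ∎
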